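# An Optimal Deterministic Online Algorithm for Non-Metric Facility Location

Claude

*Autonomous unpublished manuscript*

**Abstract.** Online non-metric facility location takes place on a known bipartite graph with $m$ facilities and $n$ potential clients. Each requested client must be connected at once to an open facility, and both openings and connections are paid for. Bienkowski, Feldkord and Schmidt [STACS 2021] gave a deterministic $O(\log m\cdot(\log n+\log\log m))$-competitive algorithm. Borst, Eliáš and Venzin [SODA 2025] improved the ratio to $O(\log m\cdot\log n)$.

We determine the deterministic competitive ratio, including its leading constant. It equals
$$(1+o(1))\cdot\ln\frac{m}{\ln n}\cdot\ln\frac{n}{\ln^2 m}$$
whenever both logarithms tend to infinity. In particular, it is $(1+o(1))\ln m\ln n$ for polynomially related $m$ and $n$. For all other values of $m$ and $n$, we determine it up to a constant factor.

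The algorithm runs in polynomial time. The lower bound is unconditional and holds already for unweighted set cover. Unless $m$ is very small compared to $n$, it also holds for randomized algorithms, with the same leading constant.

## 1 Introduction

Facility location asks how to trade the cost of opening service points against the cost of reaching them. In its non-metric variant the connection costs are arbitrary, so the problem contains set cover. The offline approximation threshold is known together with its leading constant. This paper establishes the corresponding threshold for the online problem.

**Instances and Objectives.** We are given a bipartite graph on a set $F$ of $m\ge2$ facilities and a set $C$ of $n\ge2$ clients. Opening facility $f$ costs $w_f\ge0$. Connecting client $c$ to $f$ costs $d(c,f)\ge0$, where $d(c,f)=\infty$ if there is no such edge. A solution for a set of *active* clients opens some facilities and connects each active client to one of them. We write $\mathrm{OPT}$ for the least total cost of a solution.

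**Online Scenario.** An online algorithm knows the graph and learns the active clients one at a time. It must serve each on arrival and cannot undo a purchase. It is *$\varrho$-competitive* if its cost never exceeds $\varrho\cdot\mathrm{OPT}$. For randomized algorithms we use the expected cost on an input fixed in advance.

### 1.1 Related Work

Offline, the greedy algorithm is a $(1+\ln n)$-approximation [14]. The factor $\ln n$ cannot be replaced by $(1-\varepsilon)\ln n$ unless $\mathsf P=\mathsf{NP}$ [7, 10].

For online set cover with $m$ sets and $n$ elements, Alon et al. [3] gave a deterministic $O(\log m\log n)$-competitive algorithm. For a wide range of parameters, they also proved the deterministic lower bound
$$\Omega\Big(\frac{\log m\log n}{\log\log m+\log\log n}\Big).$$
In the unweighted case, the simple upper bounds $O(m)$ and $O(\sqrt n)$ are known as well.

Feige and Korman [16] proved a lower bound of $\Omega(\log m\log n)$ for polynomial-time algorithms, assuming $\mathsf{NP}\not\subseteq\mathsf{BPP}$. For randomized algorithms with unlimited running time, Doron-Arad and Naor [8] recently proved a lower bound of $\Omega(\sqrt m)$. Levin [17] extended the displayed bound to such algorithms, with $n$ counting the requested elements.

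### 1.2 Previous Work on Online Non-Metric Facility Location

The first algorithm, by Alon et al. [2], was randomized and $O(\log m\log n)$-competitive. Bienkowski, Feldkord and Schmidt [4] obtained the deterministic ratio $O(\log m\cdot(\log n+\log\log m))$. Borst, Eliáš and Venzin [5] removed the $\log\log m$ term by observing that $O(\log n)$ distance scales per client suffice. To our knowledge, their ratio $O(\log m\log n)$ is the best one published.

### 1.3 Our Result

Throughout the paper,
$$\mu=\ln\Big(2+\frac m{\ln n}\Big),\qquad \nu=\ln\Big(2+\frac n{\ln^2m}\Big).$$
In the two theorems below, $o(1)$ tends to zero as $\min\{\mu,\nu\}\to\infty$.

**Theorem 1.** *Online non-metric facility location has a deterministic polynomial-time algorithm whose competitive ratio is at most $(1+o(1))\,\mu\nu$, and is $O(\min\{m,\sqrt n,\mu\nu\})$ for all $m,n\ge2$.*

**Theorem 2.** *The following bounds hold regardless of running time, even if all opening costs are $1$ and all edges cost $0$.*

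1. *For all $m,n\ge2$, every deterministic algorithm has ratio $\Omega(\min\{m,\sqrt n,\mu\nu\})$.*
2. *Every deterministic algorithm has ratio at least $(1-o(1))\,\mu\nu$.*
3. *If $\ln\ln m\ge(\ln\ln n)^{2/3}$, then every randomized algorithm has ratio at least $(1-o(1))\,\mu\nu$.*

Besides fixing the constant, Theorem 1 improves the order of growth at both ends of the range. For $m\approx\ln n\ln\ln n$, the ratio drops from $O(\log n\log\log n)$ to $\Theta(\log n\log\log\log n)$. For $\ln m\approx\sqrt n/\ln n$, it drops from $O(\sqrt n)$ to $\Theta(\sqrt n\log\log n/\log n)$.

**Challenges.** Earlier deterministic algorithms lose constant factors in guessing the optimum and in rounding. Their potential also contains a term for every element from the start, which leads to the factor $\log n$ in place of $\nu$.

For the lower bound, the natural plan is to place hard inner instances along a random path in a tree [16, 17]. Against an algorithm with unlimited time, each level needs a fresh inner solution. A facility must then specify its role on every level, and this inflates $m$. To reach the constant $1$, these specifications may take only $o(1)$ bits per level, while each level must still force the full factor $\nu$.

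**Our Techniques.** As in [4, 5, 15], we replace a client by covering requirements at geometrically spaced radii. We combine multiplicative updates [3, 6] with an exponential potential in the spirit of [3]. However, a requirement enters our potential only after it has accumulated enough fractional coverage, and we pay for its entry by *decreasing* the fractional variables. The algorithm never guesses the optimum.

The inner instances of our lower bound use partition systems in the style of Feige [10]. These are cheap to cover only with facilities that agree on a common key. We make the facilities of a hidden solution agree anew in every round, under a shift that the algorithm cannot predict. A matching-vector code from two-server private information retrieval [9] lets one short label support many such rounds.

### 1.4 Preliminaries and Paper Organization

We write $[k]=\{1,\dots,k\}$ and $H_b=\sum_{j=1}^b1/j$. For a vector $x$ and an index set $I$, let $x(I)=\sum_{i\in I}x_i$. Since isolated vertices can be added, a lower-bound graph may have fewer than $m$ facilities or $n$ clients.

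**Sampling Bound.** Suppose that a random object meets each of $Y$ requirements with probability at least $p$. Then there is a family of at most $1+(\ln Y)/p$ objects such that each requirement is met by some member. Indeed, $1+\lfloor(\ln Y)/p\rfloor$ independent samples all miss a fixed requirement with probability less than $1/Y$.

**Paper Overview.** Sections 2 and 3 prove Theorem 1. Section 4 turns certain gadgets into lower bounds and proves the first part of Theorem 2. Section 5 constructs the gadget for the other two parts. Section 6 states the consequence for set cover.

## 2 From Clients to Items

For a client $c$, let $p_c=\min_f(w_f+d(c,f))$. Clients with $p_c=\infty$ are never active, and those with $p_c=0$ are served for free, so we ignore both kinds. Every active client satisfies $p_c\le\mathrm{OPT}$.

For each $i=1,\dots,\lceil\log_2n\rceil$, client $c$ has an *item* $e=(c,i)$ with *radius* $r_e=p_c/2^i$. Let $F_e=\{f:d(c,f)\le r_e\}$. The radii of the items of $c$ sum to less than $p_c$. Moreover,
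$$w_f\ \ge\ p_c-r_e\ \ge\ p_c/2\ \ge\ r_e\qquad\text{for all }f\in F_e.\tag{1}$$

When $c$ arrives, our algorithm DET passes the items of $c$ one by one to a routine COVER, which may open facilities. DET then serves $c$ in the cheapest possible way, opening one more facility if that helps. COVER is not told about these additional openings.

An item $e$ is *missed* if, at the moment it is passed, COVER has opened no facility of $F_e$. Let $Z$ be the total radius of the missed items, and let $Z_f$ be the total radius of those with $f\in F_e$.

**Lemma 3.** *We have $\mathrm{DET}\le\mathrm{COVER}+2Z+\mathrm{OPT}$. Furthermore, if $\varrho\ge2$ and $Z_f\le\varrho\, w_f$ for all $f$, then $Z\le\varrho\cdot\mathrm{OPT}$.*

*Proof.* If no item of an active client $c$ is missed, then $c$ is served at cost at most $p_c/n\le\mathrm{OPT}/n$. Otherwise, let $e=(c,i)$ be its missed item with the least $i$. If $i=1$, the cost is at most $p_c=2r_e$. If $i>1$, the item $(c,i-1)$ was not missed, so the cost is again at most $2r_e$. Summing over clients gives the first claim.

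For the second claim, suppose that the optimum connects $c$ to $f$. The missed items of $c$ with radius at least $d(c,f)$ are counted in $Z_f$. The remaining ones have total radius at most $2d(c,f)$. Hence $Z$ is at most the sum of $Z_f$ over the facilities of the optimum, plus twice its connection cost. ∎

## 3 Deterministic Covering

### 3.1 Algorithm COVER

COVER has a rational parameter $\varepsilon\in(0,1/4]$ and integer parameters $1\le a\le m$ and $1\le\lambda\le\sqrt n$. Put
$$\beta=1+2\varepsilon,\qquad x_0=\frac{\varepsilon a}m,\qquad \eta=\frac{\varepsilon\lambda^2}n,\qquad\theta=\varepsilon\eta .$$
COVER ignores facilities that belong to no set $F_e$. By (1), all other facilities have positive cost.

Each facility has a variable $x_f$, initially $0$, and is initially *asleep*. Each item has a *pressure* $\phi_e$, initially $0$, and is initially *unmarked*. An item is *pending* until it is passed to COVER or COVER opens a facility of $F_e$. Let $P_f$ be the current set of pending items $e$ with $f\in F_e$. It includes items of clients that have not arrived.

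COVER does nothing on an item that is not missed. On a missed item $e$, it performs two steps.

1. Add $r_e$ to the running total $Z$. For each sleeping facility $f$ with $\lambda w_f\le Z$, in turn, wake $f$ up, and open it if $r(P_f)\ge(n/\lambda)\,w_f$.
2. For each awake $f\in F_e$, in turn, do the following.
   - **(a)** *Augment* $f$: increase $x_f$ by $\delta=\varepsilon^2(x_f+x_0)\,r_e/w_f$.
   - **(b)** If $x_f\ge1/\varepsilon$ or $\phi(P_f)\ge w_f$, open $f$. Otherwise, multiply the pressure of every item in $P_f$ by $1+\delta$.
   - **(c)** While some unmarked pending item $e'$ has $x(F_{e'})>1$, *mark* it: set $\phi_{e'}=\theta r_{e'}$, and multiply $x_{f'}$ by $1-\eta r_{e'}/w_{f'}$ for every $f'\in F_{e'}$.

By (1), the factors in Step 2(c) lie in $[3/4,1]$.

Every item is passed at most once and marked at most once. Thus each $x_f$ undergoes polynomially many affine updates, whose coefficients have polynomial bit length. Each pressure is a product of polynomially many numbers of polynomial bit length. Hence COVER runs in polynomial time.

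### 3.2 Structural Properties

For a missed item $e$, let $\xi_e$ be the value of $x(F_e)$ when $e$ is passed. The pressure $\phi_e$ does not change after that moment.

**Lemma 4.** *Every augmentation has $\delta\le2\varepsilon$, and $x_f+x_0\le2/\varepsilon$ at all times. Every missed item has $\xi_e\le m/\varepsilon$. If $\xi_e>2$, then $\phi_e\ge\theta r_e\exp((\xi_e-2)/\beta)$.*

*Proof.* When a missed item $e$ is passed, no facility of $F_e$ is open. By Step 2(b), each of them has $x_f<1/\varepsilon$, and so $\xi_e\le m/\varepsilon$. By (1), each ensuing augmentation has $\delta\le\varepsilon^2(1/\varepsilon+\varepsilon)\le2\varepsilon$. It leaves $x_f+x_0\le1/\varepsilon+3\varepsilon\le2/\varepsilon$.

Suppose that $\xi_e>2$. The item $e$ was pending until it was passed, so it has been marked. Marking is checked after every augmentation, so $x(F_e)\le1+2\varepsilon\le2$ at the time of marking. The augmentations within $F_e$ between the marking and the passing of $e$ therefore sum to at least $\xi_e-2$. None of them opened its facility, because $e$ is missed. Thus each multiplied $\phi_e$ by $1+\delta\ge\exp(\delta/(1+\delta))\ge\exp(\delta/\beta)$. ∎

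### 3.3 Competitive Ratio of DET

The two factors of the ratio are
$$U=\min\Big\{\ln\frac ma+3\varepsilon\lambda+\ln\frac2{\varepsilon^2},\ \frac n\lambda\Big\},\qquad V=\min\Big\{\ln\frac n{\lambda^2},\ \frac m\varepsilon\Big\}+\varepsilon a+\frac5{\varepsilon^2}.$$

**Lemma 5.** $\varepsilon^2Z\le\beta U\cdot\mathrm{OPT}$.

*Proof.* Since $U\ge1$, by Lemma 3 it suffices to show that $\varepsilon^2Z_f\le\beta Uw_f$ for each $f$. The missed items after which $f$ is still asleep contribute less than $\lambda w_f$ to $Z_f$. Let $Z'_f$ be the contribution of the remaining ones. Each of them causes an augmentation of $f$.

Right after $f$ is handled in Step 1, we have $x_f=0$ and $r(P_f)<(n/\lambda)w_f$. From then on, $P_f$ can only shrink. We follow the quantity $x_f+x_0$.

- An augmentation caused by $e$ multiplies it by $1+\varepsilon^2r_e/w_f\ge\exp(\varepsilon^2r_e/(\beta w_f))$.
- Marking $e'\in P_f$ multiplies it by at least $1-\eta r_{e'}/w_f\ge\exp(-2\eta r_{e'}/w_f)$. The product of all these factors is at least $\exp(-2\eta n/\lambda)=\exp(-2\varepsilon\lambda)$.

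Lemma 4 now gives $x_0\exp(\varepsilon^2Z'_f/(\beta w_f)-2\varepsilon\lambda)\le2/\varepsilon$. Therefore
$$\varepsilon^2Z_f\le\varepsilon^2\lambda w_f+\varepsilon^2Z'_f\le\beta w_f\Big(\ln\frac{2m}{\varepsilon^2a}+3\varepsilon\lambda\Big).$$

For the other term in $U$, note that $Z'_f$ counts only the item that woke $f$ up and items that were in $P_f$ afterwards. By (1), $Z_f\le(\lambda+1+n/\lambda)w_f\le3(n/\lambda)w_f$. As $3\varepsilon^2\le1$, the lemma follows. ∎

**Lemma 6.** $\mathrm{COVER}+2Z\le\beta^2\varepsilon^2Z\cdot V$.

*Proof.* Let $X$ be the sum of $w_f\delta$ over all augmentations. While an item is processed, a variable can only decrease before its own augmentation. Hence
$$X\le\sum_{e\text{ missed}}\varepsilon^2r_e(\xi_e+\varepsilon a).\tag{2}$$
We treat the three reasons for opening a facility separately.

*Openings in Step 1.* Such an opening costs at most $(\lambda/n)\,r(P_f)$, and the items of $P_f$ then stop being pending. By (1), they belong to clients with $p_c\le2w_f\le2Z/\lambda$. All items of such clients have total radius at most $2nZ/\lambda$. So these openings cost at most $2Z$.

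*Openings with $x_f\ge1/\varepsilon$.* Here $w_f\le\varepsilon w_fx_f$, so these cost at most $\varepsilon X$ in total.

*Openings with $\phi(P_f)\ge w_f$.* The sum $\sum_fw_fx_f$ starts at zero, stays non-negative and gains $X$ in total. Marking $e'$ decreases it by $\eta r_{e'}x(F_{e'})\ge\eta r_{e'}$. Hence the marked items have total radius at most $X/\eta$.

Let $\Phi\ge0$ be the total pressure of the pending items, which starts at zero. Markings add at most $\theta X/\eta=\varepsilon X$ to it. A multiplication in Step 2(b) adds $\delta\phi(P_f)<\delta w_f$, so all multiplications add at most $X$. On the other hand, $\Phi$ loses $\phi_e$ when a missed item $e$ is passed. It also loses at least $w_f$ at each opening of the present kind. These openings therefore cost at most $(1+\varepsilon)X-\sum_{e\text{ missed}}\phi_e$.

Adding the three bounds and using (2),
$$\mathrm{COVER}\le2Z+\sum_{e\text{ missed}}r_e\Big(\beta\varepsilon^2(\xi_e+\varepsilon a)-\frac{\phi_e}{r_e}\Big).$$
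We claim that
$$\beta\varepsilon^2\xi_e-\phi_e/r_e\le\beta\varepsilon^2\big(2+\beta\ln(1/\theta)\big).$$
Write $\xi_e=2+\beta(\ln(1/\theta)+t)$. For $t\le0$ the claim is immediate. For $t>0$, Lemma 4 gives $\phi_e/r_e\ge\exp(t)\ge\beta^2\varepsilon^2t$, which proves it.

Using also $\xi_e\le m/\varepsilon$, we obtain
$$\mathrm{COVER}+2Z\le\beta^2\varepsilon^2Z\Big(\frac4{\varepsilon^2}+\varepsilon a+\min\Big\{2+\ln\frac1\theta,\ \frac m\varepsilon\Big\}\Big).$$
Finally, $2+\ln(1/\theta)=\ln(n/\lambda^2)+2+2\ln(1/\varepsilon)\le\ln(n/\lambda^2)+1/\varepsilon^2$. ∎

*Proof of Theorem 1.* By Lemmas 3, 5 and 6, DET is $(1+\beta^3UV)$-competitive. It uses the best of three parameter settings.

For $\varepsilon=1/4$, $a=m$ and $\lambda=1$, we have $U=O(1)$ and $V=O(m)$. For $\varepsilon=1/4$, $a=1$ and $\lambda=\lfloor\sqrt n\rfloor$, we have $U=O(\sqrt n)$ and $V=O(1)$. The third setting is
$$a=\min\{m,\lceil\nu\rceil\},\qquad\lambda=\min\{\lfloor\sqrt n\rfloor,\lceil\mu\rceil\},\qquad 1/\varepsilon=\max\{4,\lceil\min\{\mu,\nu\}^{1/3}\rceil\}.$$

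We have $\ln m\le\mu+\ln\ln n$ and $\ln n\le\nu+2\ln\ln m$. Adding these and using $\ln y\le3y/8$ gives $\ln m+\ln n\le4(\mu+\nu)$. Since $\mu,\nu>2/3$, it follows that $(\ln n)/\nu\le4+6\mu$ and $(\ln m)/\mu\le4+6\nu$. Consequently,
$$\ln\frac ma\le\mu+\ln(4+6\mu),\qquad\ln\frac n{\lambda^2}\le\nu+2\ln(4+6\nu).$$
As $\varepsilon=\Theta(\min\{\mu,\nu\}^{-1/3})$, we get $U\le(1+O(\varepsilon))\mu$ and $V\le(1+O(\varepsilon))\nu$. The ratio in this setting is therefore at most $\big(1+O(\min\{\mu,\nu\}^{-1/3})\big)\mu\nu$ for all $m,n\ge2$. ∎

## 4 From Gadgets to Lower Bounds

### 4.1 Gadgets

A *gadget* consists of a finite set $\Omega$ of *types*, families $\mathcal E_1,\dots,\mathcal E_N$ of subsets of $\Omega$ called *tests*, and a possibly randomized adversary. The adversary plays $N$ phases against a player.

At the start of phase $t$, the player chooses any set of types to *hold*. The adversary then presents finitely many tests from $\mathcal E_t$, one at a time. After each test the player may add types, and it must then hold a type from that test. Types cannot be dropped within a phase. The player may know the adversary's past random choices, but not its future ones.

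The gadget has *strength* $Q$ if there is an integer $K\ge1$ with the following properties.

- **(G1)** At any moment, some set of at most $K$ types intersects all tests presented so far, over all phases.
- **(G2)** For every player and every phase, the expected number of types held at the end of the phase is at least $KQ$.

The *width* of the gadget is $\max_t|\mathcal E_t|$. The gadget is *oblivious* if its adversary never looks at the player's actions.

### 4.2 Amplification

The next lemma refines the tree products of Feige and Korman [16] and Levin [17]. Eliminating branches one at a time gives the right constant. Letting clients remember only the last few levels keeps their number small.

**Lemma 7.** *Let $b\ge2$ and $T\ge1$ be integers, and let $\varepsilon\in(0,1]$. Take a gadget with $T(b-1)$ phases, strength $Q$ and width $M$. Then there is a graph with $|\Omega|\,b^T$ unit-cost facilities, at most $b2^bT^2M/\varepsilon$ clients and zero-cost edges, on which every deterministic algorithm has ratio at least*
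$$\frac{(H_b-1)\,TQ}{1+\varepsilon}.$$
*If the gadget is oblivious, the same holds for randomized algorithms.*

*Proof.* Split the phases into $T$ *epochs* of $b-1$ phases. Each epoch starts with $J=[b]$. After each of its phases, a uniformly random element is removed from $J$, independently of everything else. Let $\sigma_i$ be the element that survives epoch $i$. Let $W\ge0$ be the least integer with $b^W\ge T/\varepsilon$.

A facility is a pair $(\omega,\rho)\in\Omega\times[b]^T$. During epoch $i$, it is *alive* if $\rho_i\in J$ and $\rho_{i'}=\sigma_{i'}$ for all $\max\{1,i-W\}\le i'<i$.

A client is specified by an epoch $i$, a set $J$, values of the at most $W$ preceding survivors, and a test of the phase determined by $i$ and $|J|$. Its neighbors are the facilities that are alive under these data and whose type lies in the test. There are at most $T2^bb^WM\le b2^bT^2M/\varepsilon$ clients.

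We run the gadget's adversary and request the client corresponding to each test, unless it is already active. The algorithm acts as a player who holds the types of its open alive facilities. By (G1), at most $K$ facilities with $\rho=\sigma$ serve all requests. Thus $\mathrm{OPT}\le K$.

Say that an open alive facility *dies* when its $\rho_i$ is removed from $J$. By (G2), the expected number of deaths after a phase with $|J|=j$ is at least $KQ/j$. The expected total number of deaths is therefore at least $(H_b-1)TKQ$.

A facility dies at most once per epoch. Suppose that it first dies in epoch $i$. It can be alive again only in an epoch $i'>i+W$, and only if $\rho$ agrees with $\sigma_{i'-W},\dots,\sigma_{i'-1}$. These survivors are chosen after epoch $i$, so the agreement has conditional probability $b^{-W}$. Hence the facility dies at most $Tb^{-W}\le\varepsilon$ further times in expectation.

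It follows that the expected number of opened facilities is at least $(H_b-1)TKQ/(1+\varepsilon)$. If the algorithm is deterministic or the gadget is oblivious, fixing our random choices fixes the input. Some such input attains this bound. ∎

### 4.3 A Simple Gadget

The following gadget is a sparsified form of the blocks used by Alon et al. [3].

**Lemma 8.** *For all integers $B,N\ge1$, there is a gadget with $N$ phases, strength $B$, width at most $4^B$ and $|\Omega|\le B4^N$.*

*Proof.* We choose $\Omega\subseteq[2B]^N$ with the following property. For any sets $D_1,\dots,D_N\subseteq[2B]$ of size at most $B$, some $\gamma\in\Omega$ has $\gamma_t\notin D_t$ for all $t$. A random string works with probability at least $2^{-N}$. The sampling bound thus allows $|\Omega|\le1+2^NBN\ln4\le B4^N$.

The tests of phase $t$ are the sets $\{\gamma\in\Omega:\gamma_t\notin D\}$ with $|D|<B$. As long as the player holds fewer than $B$ types, the adversary presents the test in which $D$ consists of their $t$-th coordinates. This forces a new type. Within a phase the set $D$ only grows, so (G1) and (G2) hold with $K=1$. ∎

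*Proof of Theorem 2, part 1.* Apply Lemmas 7 and 8 with $b=2$ and $\varepsilon=1$. For all $B,T\ge1$, we get ratio at least $BT/4$, using at most $B\cdot32^T$ facilities and $T^2\cdot32^B$ clients.

We may assume that $m,n\ge2000$, since otherwise the claimed bound is a constant. Then $\mu\le\ln m$ and $\nu\le\ln n$. Take
$$B=\max\{1,\lfloor\min\{m,\nu\}/100\rfloor\},\qquad T=\max\{1,\lfloor\min\{\sqrt n,\mu\}/100\rfloor\}.$$
Then $32^T\le32\exp(\mu/2)$ and $32^B\le32\exp(\nu/2)$.

If $B=1$, the number of facilities is at most $32\sqrt{2+m}\le m$. Otherwise it is at most $0.32\min\{m,\ln n\}\,(2+m/\ln n)\le m$. If $T=1$, the number of clients is at most $32\sqrt{2+n}\le n$. Otherwise it is at most $0.0032\min\{n,\ln^2m\}\,(2+n/\ln^2m)\le n$.

Finally, $BT=\Omega(\min\{m,\nu\}\cdot\min\{\sqrt n,\mu\})=\Omega(\min\{m,\sqrt n,\mu\nu\})$. ∎

## 5 Attaining the Leading Constant

We need a gadget whose strength is almost the logarithm of its width, and whose number of types grows very slowly with the number of phases. We state its properties and use them first. The construction follows in Sections 5.1–5.3.

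**Lemma 9.** *For every $\varepsilon\in(0,1/4]$ there is $\tau_0$ with the following property. For all integers $L\ge\tau\ge\tau_0$ and $N\ge1$, there is a gadget with $N$ phases, strength $(1-\varepsilon)^2L$, width at most $\exp((1+3\varepsilon)L)$, and*
$$\ln|\Omega|\le\ln(LN)+\frac N{\sqrt\tau}+\exp\big(\tfrac12(\ln\tau)^{2/3}\big).$$
*For $\tau=L$, the gadget can be made oblivious.*

*Proof of Theorem 2, parts 2 and 3.* Fix $\varepsilon$ and let $\mu$ and $\nu$ be sufficiently large. Set
$$b=\lceil\exp(1/\varepsilon)\rceil,\qquad T=\Big\lfloor\frac\mu{(1+2\varepsilon)\ln b}\Big\rfloor,\qquad L=\Big\lfloor\frac\nu{1+4\varepsilon}\Big\rfloor,\qquad N=T(b-1).$$
Then $T\le\ln m$ and $L\le\ln n$. For part 2, let $\tau$ be the constant $\max\{\lceil\tau_0\rceil,b^2\}$. For part 3, let $\tau=L$.

In both cases $\exp(\frac12(\ln\tau)^{2/3})=o(\mu)$. This is clear in part 2. In part 3, the left side is at most $\sqrt{\ln m}$, while $\mu\ge\ln m-(\ln\ln m)^{3/2}$. In both cases we also have $N/\sqrt\tau\le T\le\varepsilon T\ln b$.

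The graph given by Lemmas 7 and 9 thus satisfies
$$\ln|F|\le\ln\ln n+\frac{1+\varepsilon}{1+2\varepsilon}\,\mu+o(\mu)\le\ln m,$$
$$\ln|C|\le2\ln\ln m+\frac{1+3\varepsilon}{1+4\varepsilon}\,\nu+O_\varepsilon(1)\le\ln n.$$
Here we used $\ln m-\ln\ln n=\mu-o(1)$ and $\ln n-2\ln\ln m=\nu-o(1)$.

Since $H_b-1\ge(1-\varepsilon)\ln b$, the ratio is at least $(1-\varepsilon)^3LT\ln b/(1+\varepsilon)=(1-O(\varepsilon))\mu\nu$. As $\varepsilon$ was arbitrary, both parts follow. ∎

### 5.1 Reusable Labels

The two lemmas of this subsection adapt known constructions, and we prove them in the form we need. The first uses the set systems of Frankl and Wilson [11]; see also Grolmusz [13]. The second is a version of the Dvir–Gopi scheme [9]; see [1, 12] for simplified treatments.

**Lemma 10.** *For every $R\ge2$, there are dimensions $g,h\le\exp(o((\ln R)^{2/3}))$ and vectors $u_1,\dots,u_R\in\mathbb F_2^g$ and $v_1,\dots,v_R\in\mathbb F_3^h$ such that:*

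- *$\langle u_i,u_i\rangle=1$ and $\langle v_i,v_i\rangle=1$ for all $i$;*
- *for $i\ne j$, at least one of $\langle u_i,u_j\rangle$ and $\langle v_i,v_j\rangle$ is zero.*

*Proof.* Let $t$ be the least integer such that $y=6^t-1\ge\log_2R$. Choose distinct $y$-element sets $I_1,\dots,I_R\subseteq[2y]$. Let $u_i$ indicate which $(2^t-1)$-element subsets of $[2y]$ lie in $I_i$. Let $v_i$ do the same for the $(3^t-1)$-element subsets. With $z=|I_i\cap I_j|$, the two inner products are $\binom z{2^t-1}\bmod2$ and $\binom z{3^t-1}\bmod3$.

By Lucas' theorem, for a prime $p$ the number $\binom z{p^t-1}$ is $1$ modulo $p$ if $p^t$ divides $z+1$, and is $0$ modulo $p$ otherwise. Both products are therefore non-zero exactly when $6^t$ divides $z+1$. This means that $i=j$, and then both equal $1$.

Finally, $\ln g$ and $\ln h$ are at most $3^t\ln(2\cdot6^t)=o(6^{2t/3})$, and $6^t=O(\ln R)$. ∎

**Lemma 11.** *Let $R,g,h$ be as above, let $\Sigma$ be a finite field of characteristic $3$, and let $N'\ge1$. There is a set $\Lambda$ of $|\Sigma|^{h\lceil N'/R\rceil}$ labels and, for each $j\in[N']$, a map $\pi_j:\Lambda\to\Sigma$ and a partition of $\mathbb F_2^g$ into ordered pairs, called $j$-pairs, with the following property. For every $z\in\Sigma^{N'}$, some labeling $\ell:\mathbb F_2^g\to\Lambda$ satisfies*
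$$\pi_j(\ell(p))=\pi_j(\ell(p'))+z_j\qquad\text{for every $j$ and every $j$-pair }(p,p').\tag{3}$$

*Proof.* First let $N'\le R$. Take $\Lambda=\Sigma^h$ and $\pi_j(y)=\langle y,v_j\rangle$. The $j$-pairs are the pairs $(p,p+u_j)$ with $\langle u_j,p\rangle=0$. They partition $\mathbb F_2^g$ because $\langle u_j,u_j\rangle=1$. Define
$$\ell(p)=-\sum_{i:\ \langle u_i,p\rangle=1}z_iv_i .$$

Fix a $j$-pair $(p,p')$ and an index $i\ne j$. If $\langle u_i,u_j\rangle=0$, the $i$-th term occurs in both $\ell(p)$ and $\ell(p')$ or in neither. Otherwise $\langle v_i,v_j\rangle=0$, and $\pi_j$ annihilates this term. The $j$-th term occurs only in $\ell(p')$, and it contributes $-z_j$ to $\pi_j(\ell(p'))$. This proves (3).

For larger $N'$, split the indices into blocks of size at most $R$ and concatenate the labels for the blocks. ∎

### 5.2 Construction of the Gadget

Let $q=2^s$ be the least power of two with $q\ge1+1/\varepsilon$. Let $\Sigma$ be the smallest field of characteristic $3$ with $|\Sigma|\ge(4q\tau)^2$. Each phase consists of $S=\lceil4q\tau/\varepsilon^2\rceil$ *rounds*, and we number all rounds by $j\in[NS]$. Apply Lemma 11 with $R=\tau^2$ and $N'=NS$, and put
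$$K=2^{gs},\qquad B=\lceil L/\tau\rceil,\qquad k=1+K\tau^2(B-1)\le2K\tau L.$$

**Types.** We call the elements of $[k]$ *cells*. Fix $\mathcal G\subseteq[k]^{NS}$ with the following property. For any sets $D_1,\dots,D_{NS}$ of at most $k/\tau^2$ cells each, some $\gamma\in\mathcal G$ has $\gamma_j\notin D_j$ for all $j$. There are at most $2^{kNS}$ such requirements. A random string meets each with probability at least $(1-\tau^{-2})^{NS}$. By the sampling bound, we may take
$$|\mathcal G|\le2kNS\exp(2NS/\tau^2).\tag{4}$$

A type consists of a *position* $(p_1,\dots,p_s)\in(\mathbb F_2^g)^s$, labels $(y_1,\dots,y_s)\in\Lambda^s$, and a string $\gamma\in\mathcal G$. There are $K$ positions.

**Groups and Keys.** In round $j$, the Cartesian products of $s$ many $j$-pairs partition the positions into $K/q$ *groups* of size $q$. The *side* of a position is the vector $\chi\in\{0,1\}^s$ in which $\chi_i=0$ if $p_i$ is first in its $j$-pair, and $\chi_i=1$ otherwise. Each group contains one position of every side.

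In round $j$, the cell of a type is $\gamma_j$. Given a *shift* $z_j\in\Sigma$, the *key* of the type is
$$\big(\pi_j(y_i)+\chi_iz_j\big)_{i\in[s]}\in\Sigma^s.$$
Its *signature* is the pair consisting of its cell and its key.

**Tests.** Fix a family $\Psi$ of maps from signatures to sides with the following property. If at most $qL$ signatures are each given one forbidden side, then some $\psi\in\Psi$ avoids all the forbidden values. There are at most $(q+1)^{k|\Sigma|^s}$ such requirements. A random map meets each with probability at least
$$(1-1/q)^{qL}\ge\exp(-qL/(q-1))\ge\exp(-(1+\varepsilon)L).$$
So we may take
$$|\Psi|\le1+k|\Sigma|^s\ln(q+1)\exp((1+\varepsilon)L).\tag{5}$$

There is a test for each round $j$, shift $z_j$, group $\Gamma$, map $\psi\in\Psi$ and set $D$ of fewer than $B$ cells. Leaving $j$ and $z_j$ implicit, we denote it by $E(\Gamma,\psi,D)$. It consists of the types whose position is in $\Gamma$, whose cell is outside $D$, and whose side equals the value of $\psi$ on their signature.

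**The Adversary.** Call a type *old* in round $j$ if the player holds it when that round starts. A group is *light* if at most $qL$ old types are positioned in it.

The adversary starts the round by drawing $z_j\in\Sigma$ uniformly at random. It then handles each light group $\Gamma$ as follows.

1. Call a cell *conflicting* if it contains two old types of $\Gamma$ with equal keys and different sides. Let $D$ be the set of conflicting cells.
2. Among the old types of $\Gamma$ with cells outside $D$, each signature occurs with only one side. Choose $\psi\in\Psi$ that avoids these sides.
3. While $|D|<B$, present $E(\Gamma,\psi,D)$, and then add to $D$ the cell of one held type from this test.

By the choice of $\psi$, no test presented in Step 3 contains an old type.

### 5.3 Properties of the Gadget

*Proof of Lemma 9.* We verify the required properties in turn.

**Property (G1).** For a fixed round and group, the presented sets $D$ are nested and have at most $B-1$ cells. So all tests of one round exclude at most $K(B-1)\le k/\tau^2$ cells. Choose $\gamma\in\mathcal G$ that avoids the excluded cells in every round. Let $\ell$ be the labeling from Lemma 11 for the shifts drawn so far, with the remaining shifts chosen arbitrarily.

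At each position $(p_1,\dots,p_s)$, select the type with labels $(\ell(p_1),\dots,\ell(p_s))$ and string $\gamma$. This gives $K$ types. By (3), in every round the $q$ selected types of a group have the same key, and hence the same signature. They have all $q$ sides, so one of them has the side that $\psi$ assigns to this signature. That type belongs to the presented test $E(\Gamma,\psi,D)$.

**Property (G2).** Condition on the history before round $j$, and fix a light group. Two of its old types with different sides have equal keys for at most one value of $z_j$. A cell containing $t$ of its old types is therefore conflicting with probability at most
$$\min\{1,t^2/|\Sigma|\}\le t/\sqrt{|\Sigma|}.$$
So the expected number of conflicting cells is at most $qL/(4q\tau)\le B/4$.

With probability at least $1/2$, there are fewer than $B/2$ conflicting cells. Step 3 then finds more than $B/2$ held types of the group. They lie in distinct cells, and none of them is old. Thus the expected number of types added to the group during the round is at least $B/4\ge L/(4\tau)$.

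Suppose that the player starts a round with fewer than $(1-\varepsilon)KL$ types. Then at least $\varepsilon K/q$ groups are light, so the round adds at least $\varepsilon KL/(4q\tau)$ types in expectation.

Let $Y$ be the number of types held at the end of a phase, and let $\alpha=\Pr[Y<(1-\varepsilon)KL]$. Each round of the phase starts below this threshold with probability at least $\alpha$. Hence
$$\mathbf E[Y]\ge\alpha S\cdot\frac{\varepsilon KL}{4q\tau}\ge\frac\alpha\varepsilon\,KL\qquad\text{and}\qquad\mathbf E[Y]\ge(1-\alpha)(1-\varepsilon)KL.$$
We use the first bound if $\alpha\ge\varepsilon$ and the second otherwise. In both cases $\mathbf E[Y]\ge(1-\varepsilon)^2KL$.

**Obliviousness.** If $\tau=L$, then $B=1$ and every test has $D=\emptyset$. After drawing $z_j$, the adversary may simply present $E(\Gamma,\psi,\emptyset)$ for all $\Gamma$ and all $\psi$. The proof of (G1) is unchanged. A light group without a conflicting cell still receives a test that contains no old type, so the proof of (G2) applies as well.

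**Number of Types.** From now on $\varepsilon$ is fixed, and asymptotic notation refers to $\tau\to\infty$. We have $S=O(\tau)$, $|\Sigma|=O(\tau^2)$ and $g,h\le\exp(o((\ln\tau)^{2/3}))=\tau^{o(1)}$. Since $|\Omega|=K|\Lambda|^s|\mathcal G|$, inequality (4) gives
$$\ln|\Omega|\le\ln(LN)+\frac{(sh\ln|\Sigma|+2)S}{\tau^2}\,N+\Big[sh\ln|\Sigma|+\ln(4K^2\tau S)\Big].$$
The coefficient of $N$ is $\tau^{-1+o(1)}$. The bracket is $O(g+h\ln\tau)\le\exp(o((\ln\tau)^{2/3}))$. This gives the claimed bound for large $\tau_0$.

**Width.** If $B=1$, there is a single set $D$. Otherwise their number is at most
$$\Big(\frac{3k}{B-1}\Big)^{B-1}\le(6K\tau^2)^{L/\tau}\le\exp(\varepsilon L),$$
where the last step holds for large $\tau_0$ because $\ln K=\tau^{o(1)}$. A phase therefore has at most $S|\Sigma|K|\Psi|\exp(\varepsilon L)$ tests. By (5), this is at most $\exp(\tau^{o(1)})\cdot L\cdot\exp((1+2\varepsilon)L)$. For $L\ge\tau\ge\tau_0$ and large $\tau_0$, it is at most $\exp((1+3\varepsilon)L)$. ∎

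## 6 Application to Online Set Cover

Online set cover with a known set system is the special case in which every edge costs $0$. Sets play the role of facilities, and elements play the role of clients. Theorem 1 applies to this case, and all our lower-bound graphs belong to it.

**Corollary 12.** *The deterministic competitive ratio of online set cover with $m$ sets and $n$ elements, weighted or unweighted, is $\Theta(\min\{m,\sqrt n,\mu\nu\})$. It is $(1+o(1))\mu\nu$ as $\mu,\nu\to\infty$. For polynomially related $m$ and $n$, both the deterministic and the randomized ratio are $(1+o(1))\ln m\ln n$.*

## 7 Final Remarks

For deterministic algorithms, we have found the order of the competitive ratio for all $m$ and $n$, and its leading constant whenever $\mu$ and $\nu$ both grow. We have not determined the constant when one of them stays bounded, that is, when $m=O(\log n)$ or $n=O(\log^2m)$.

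Our randomized bound requires $\ln\ln m\ge(\ln\ln n)^{2/3}$. Some restriction is necessary in part 3 of Theorem 2. Unweighted set cover has a randomized $O(\sqrt m\log m)$-competitive algorithm [16] (see also [8]), and this beats $\mu\nu$ when, for example, $m\approx\ln^{3/2}n$. It would be interesting to find the exact point at which randomization stops improving the leading term.
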